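\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\ch}{{\cal H}}
\newcommand{\ck}{{\cal K}}
\newcommand{\cf}{{\cal F}}
\newcommand{\nn}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\begin{document}
\title{Optimal commuting approximation of\\ extensive quantum observables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that any $M$ sums of one-site observables of $n$ quantum spins are
within operator norm $O(\sqrt{n\log M})$ of mutually commuting observables.
The bound is optimal for fixed $M\ge3$ and for $n^{10}\le M\le e^n$.
This is a sharp form of the approximation postulated by von Neumann and proved
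qualitatively by Ogata.
\end{abstract}

\section{Introduction}
For positive matrices $A,B$ and $0\le s\le1$, Audenaert et al.\ \cite{fc} proved
\begin{align}\label{fci}
2\Tr A^sB^{1-s}\ge\Tr(A+B-|A-B|),
\end{align}
and Ogata \cite{o1} extended this to all von Neumann algebras.
It gives the Chernoff bound for one test between two states of $n$ quantum
systems. Here we ask what happens when many tests are applied to the same
$n$ systems. Classically the tests do not interfere, and the Chernoff and union
bounds control $M$ sums of bounded independent variables at once, with precision
$\sqrt{n\log M}$. The corresponding quantum observables do not commute.
Von Neumann \cite{vn} based his treatment of statistical mechanics on the
postulate that such macroscopic observables can be replaced by nearby commuting
ones. We prove that, for spins, this replacement costs no more in operator norm
than the classical fluctuation $\sqrt{n\log M}$.

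Small commutators do not suffice for this. Two almost commuting self-adjoint
matrices are close to commuting ones \cite{lin}, but three need not be
\cite{dav}. Ogata \cite{o2} proved the postulate for a fixed finite family of
translation invariant sums of one-site observables, with an error $o(n)$ and no
rate. Herrera \cite{her} obtained the error $O(n^{6/7})$ for the total spin of
$n$ qubits. To our knowledge this is the best earlier estimate.

Let $\ch=\bigotimes_{i=1}^n{\mathbb C}^{d_i}$, where $d_i\le d$ and $d\ge2$.
We call $Z$ {\em additive of size $c$} if $Z=\sum_iZ_i$, where $Z_i$ acts on the
$i$-th factor and $\nn{Z_i}\le c$. The terms may vary arbitrarily with $i$.
Our main result is:

\begin{thm}\label{main}
Let $M\ge2$, and let $X_1,\dots,X_M$ be self-adjoint and additive of size $1$.
There are mutually commuting self-adjoint operators $Y_1,\dots,Y_M$ on $\ch$
such that
\begin{align}\label{mi}
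\max_j\nn{X_j-Y_j}\le C\sqrt{n\,\min\{\log M\log d,\ M\}},
\end{align}
where $C$ is an absolute constant.
\end{thm}

For fixed $M$ the error is $O(\sqrt n)$, uniformly in the local dimension.
For fixed $d$ it is $O(\sqrt{n\log M})$. Neither order can be improved:

\begin{prop}\label{lower}
Let all $d_i=2$, and let $\varepsilon$ be the infimum of $\max_j\nn{X_j-Y_j}$
over commuting self-adjoint tuples $Y$.
\begin{enumerate}
\item[(i)] For the three sums of Pauli matrices, $\varepsilon\ge\sqrt{n+1}-1$.
\item[(ii)] If $n$ is large and $n^{10}\le M\le e^n$, there are
$X_1,\dots,X_M$ as in Theorem \ref{main} with
$\varepsilon\ge\frac1{50}\sqrt{n\log M}$.
\end{enumerate}
\end{prop}

Thus, for qubits, every family of $M$ additive observables has a commuting
approximation with error $o(n)$ if and only if $M=e^{o(n)}$.
The postulate also holds for this many interacting Hamiltonians:

\begin{cor}\label{local}
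Consider a cube of $n$ sites in ${\mathbb Z}^\nu$ with local dimension $d$.
Let $M\ge2$ and $X_j=\sum_xh_{j,x}$, $1\le j\le M$, where $h_{j,x}$ is
self-adjoint, has norm at most $1$, and is supported within distance $r$ of the
site $x$. There are commuting self-adjoint $Y_j$ with
\[
\frac1n\nn{X_j-Y_j}\le C_{\nu,r,d}
\min\Big\{\Big(\frac{\log M}{n}\Big)^{\frac1{2\nu+2}},
\Big(\frac Mn\Big)^{\frac1{\nu+2}}\Big\}.
\]
\end{cor}

Together with (\ref{fci}), the theorem gives one projective measurement that
serves for all pairs of hypotheses:

\begin{cor}\label{test}
Let $\varphi_1,\dots,\varphi_q$, $q\ge2$, be product states with densities
$\bigotimes_iA_{a,i}$. Let $0<s<1$ and
$\Delta_{ab}=\sum_i(1-\Tr A_{a,i}^sA_{b,i}^{1-s})$.
There is one orthonormal basis of $\ch$ such that, whenever $\Delta_{ab}>0$,
some projection $T_{ab}$ diagonal in this basis satisfies
\[
\varphi_a(1-T_{ab})+\varphi_b(T_{ab})\le\frac{Cn\log q\log d}{\Delta_{ab}^2}.
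\]
\end{cor}

We do not know whether the factor $\log d$ in (\ref{mi}) is needed, nor the
exact order when $M$ is unbounded but small compared with every power of $n$.
The errors in Corollary \ref{test} are not exponentially small, and we make no
claim about efficient constructions.

The proof first constructs an approximate joint measurement whose outcomes have
small rank, and then absorbs its dilation into $\ch$ itself.
The idea that multiplicities growing toward the tracial state can absorb the
obstruction to commutativity comes from \cite{o2,her}. Our telescoping of direct
sums is an Eilenberg swindle along a homotopy, in the spirit of \cite{voi}.
The normalization is that of the square root measurement \cite{hw}, recently
used for shadow tomography in \cite{jhl,gpstw}. Those papers give measurements
that are accurate on identical copies, rather than commuting operators that are
close in norm. The sparse Gibbs states and the $p$-norm potential below are
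adapted from online learning \cite{achkn,gls}. The main new step is
Lemma \ref{frame}, which gives the optimal accuracy and the small ranks together.

\section{Proof of Theorem \ref{main}}
Let $\tau$ be the normalized trace and $N=\dim\ch$. After subtracting scalars
and dividing by $2$, we may assume that every one-site term of every $X_j$ has
trace zero. Put
\[
\kappa=\min\{\log M\log d,M\},\quad w=K\sqrt{n\kappa},\quad
\eta=\frac wn,\quad W=\eta w=K^2\kappa .
\]
Here $K$ is a sufficiently large absolute constant. The letter $C$ denotes
absolute constants that do not depend on $K$. We look for an error $Cw$, so we
may assume $w\le n$; otherwise take $Y_j=0$. Note that
$W\ge\frac12K^2\log M$. Put $\lambda=n^{-1/2}$ if $\kappa=M$, and
$\lambda=(\log M/(n\log d))^{1/2}$ otherwise. In both cases
\begin{align}\label{par}
\lambda w\ge K\log M,\qquad n\lambda\le w,\qquad\lambda\le C/K.
\end{align}
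We often use the Cauchy--Schwarz inequality in the following form. For $F\ge0$
and a complex measure $\mu$,
\begin{align}\label{cs}
\Big(\int G\,d\mu\Big)F\Big(\int G\,d\mu\Big)^*
\le\nn\mu\int GFG^*\,d|\mu|.
\end{align}

We first choose the possible outcomes of the measurement. For
$\theta\in{\mathbb R}^M$ let $\Lambda(\theta)=\log\tau(e^{\theta\cdot X})\ge0$.
The Hessian of $\Lambda$ is a sum of $n$ one-site Duhamel covariance matrices,
so its entries are bounded by $n$. For $m\in{\mathbb Z}^M$ write
$|m|=\sum_j|m_j|$. Let $\sigma_m$ be the product state with density
$e^{\eta m\cdot X-\Lambda(\eta m)}$ with respect to $\tau$, and put
\[
y_m=(\sigma_m(X_j))_j=\nabla\Lambda(\eta m),\qquad
I_m=\eta\,m\cdot y_m-\Lambda(\eta m).
\]
Then $I_m$ is the relative entropy of $\sigma_m$ with respect to $\tau$.
As $y_0=0$, we have
\begin{align}\label{ym}
\nn{y_m}_\infty\le w|m|,\qquad0\le I_m\le W|m|^2.
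\end{align}
Let $\Pi_m$ be the spectral projection of $m\cdot X$ for
$[m\cdot y_m+w|m|,\infty)$. In particular $\Pi_0=1$. The classical Chernoff
bound gives
\begin{align}\label{rank}
\tau(\Pi_m)\le e^{-I_m-W|m|}.
\end{align}

\begin{lem}\label{label}
There is a finite set $\Gamma\subset{\mathbb Z}^M$ with the following property.
For every state $\rho$, with $x=(\rho(X_j))_j$, there is $m\in\Gamma$ such that
\[
\nn{x-y_m}_\infty\le4w,\qquad m\cdot(x-y_m)\ge2w|m|.
\]
\end{lem}
{\it Proof}
Maximize $\eta\,m\cdot x-\Lambda(\eta m)-3W|m|$ over ${\mathbb Z}^M$.
This function vanishes at $0$ and is at most $\log N-3W|m|$. Hence a maximizer
$m$ exists in the finite set $\Gamma=\{m:3W|m|\le\log N\}$.
Compare $m$ with the point where $m_j$ is replaced by $m_j\pm1$.
By the Hessian bound,
\[
\pm(x_j-y_{m,j})\le\frac w2+3w\big(|m_j\pm1|-|m_j|\big).
\]
This gives the first claim. If $m_j\ne0$, the step toward zero gives
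${\rm sgn}(m_j)(x_j-y_{m,j})\ge2w$, and the second claim follows.
$\square$

\begin{lem}\label{frame}
There are positive operators $S_m=\Pi_mS_m\Pi_m$, $m\in\Gamma$, whose sum $S$
satisfies $S\ge1$, $\tau(S)\le40$, and, for every $j$,
\begin{align}
&\pm X_j\le w(1+\log S),\label{rad}\\
&\sum_m(X_j-y_{m,j})S_m(X_j-y_{m,j})\le Cw^2S.\label{key}
\end{align}
\end{lem}
{\it Proof}
We use the set $\cf$ of product operators, the product states $\rho_F$ and the
notation $\prec$ of Lemma \ref{family}.

Fix $F\in\cf$. Let $x=(\rho_F(X_j))_j$, and choose $m=m(F)$ by
Lemma \ref{label}. We first cut $F$ down to $\Pi_m$.
Fix a smooth real function $g_0$ equal to $0$ on $(-\infty,-1]$ and to $1$ on
$[0,\infty)$. If $m\ne0$, put
\[
L=\frac{m\cdot(x-X)}{|m|},\qquad g=g_0(\lambda(L-w)),\qquad h=1-g.
\]
If $m=0$, put $g=0$ and $h=1$. By Lemma \ref{label}, the spectral subspace
$\{L\le w\}$ lies in the range of $\Pi_m$. Hence $h=\Pi_mh$ in both cases.

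Suppose $m\ne0$. The operator $L$ is additive of size $2$ and centered for
$\rho_F$. The function $g_0(v)e^{-v}$ is a Schwartz function, so it equals
$\int\gamma(s)e^{isv}ds$ with $\gamma$ Schwartz. Thus
\[
g=e^{-\lambda w}\int\gamma(s)e^{-is\lambda w}\,e^{is\lambda L}e^{\lambda L}\,ds.
\]
Here $e^{is\lambda L}$ is a product unitary. By (\ref{cs}) and
Lemma \ref{family} (i), we get $gFg\prec M^Ce^{-2\lambda w}$.
Next, conjugation by $e^{(1+is)\lambda L}$ changes each centered one-site term
of $X_j-x_j$ by at most $C\lambda(1+|s|)$, and the new term has norm at most
$2e^{4\lambda}\le3$. Centering the new terms, we obtain
\[
(X_j-x_j)e^{(1+is)\lambda L}=e^{(1+is)\lambda L}(Z_s+z_s),
\]
where $Z_s$ is additive of size $6$ and centered, and $z_s$ is a scalar with
$|z_s|\le Cn\lambda(1+|s|)\le Cw(1+|s|)$. By (\ref{cs}) and
Lemma \ref{family} (i), (ii),
\[
(X_j-x_j)gFg(X_j-x_j)\prec M^Ce^{-2\lambda w}w^2.
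\]
For large $K$, (\ref{par}) shows that $M^Ce^{-2\lambda w}$ is at most $1/16$
and at most $1/M$. Combine this with Lemma \ref{family} (iii) for $Z=X_j-x_j$.
Whether or not $m=0$, there are $F^{(0)},\dots,F^{(M)}\in\conv\cf$ such that
\[
gFg\le\frac1{16}F^{(0)},\qquad
(X_j-x_j)hFh(X_j-x_j)\le8w^2F+\frac{4w^2}MF^{(j)}.
\]
Put $\Phi(F)=\frac14F^{(0)}+\frac1{4M}\sum_{j=1}^MF^{(j)}$. This is a finite
positive combination of members of $\cf$ with total weight $\frac12$, and
\begin{align}\label{child}
gFg\le\frac14\Phi(F),\qquad
(X_j-x_j)hFh(X_j-x_j)\le8w^2F+16w^2\Phi(F).
\end{align}

We now build a weighted family that contains all of its own error terms.
By Lemma \ref{family} (i) for $F=1$, there are $F_j^\pm\in\conv\cf$ with
$e^{\pm2\lambda X_j}\le M^CF_j^\pm$. Start with the combination
$1+\frac1{2M}\sum_{j,\pm}F_j^\pm$, which has total weight $2$.
Obtain each further generation by replacing every member $F$ of the preceding
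one by the combination $\Phi(F)$. All generations together form a countable
family $F_\alpha\in\cf$ with weights $\mu_\alpha$ of sum $4$.
The operator $\Sigma=\sum_\alpha\mu_\alpha F_\alpha$ satisfies
\begin{align}\label{clos}
\sum_\alpha\mu_\alpha\Phi(F_\alpha)\le\Sigma,\qquad
\Sigma\ge1,\qquad\Sigma\ge M^{-C}e^{\pm2\lambda X_j},\qquad\tau(\Sigma)\le4.
\end{align}
Let $h_\alpha$ be the cutoff belonging to $F_\alpha$, and define
\[
S_m=4\sum_{\alpha:\,m(F_\alpha)=m}\mu_\alpha h_\alpha F_\alpha h_\alpha.
\]
We have $F\le2hFh+2gFg$ and $hFh\le2F+2gFg$. With (\ref{child}) and
(\ref{clos}), these give $\Sigma\le S\le10\Sigma$. Hence $S\ge1$ and
$\tau(S)\le40$. By operator monotonicity of the logarithm,
$\pm2\lambda X_j\le C\log M+\log S$, which implies (\ref{rad}).
Finally, sum the second inequality of (\ref{child}) over $\alpha$ and use
(\ref{clos}). Since $|x_j-y_{m,j}|\le4w$, we may replace $x_j$ by $y_{m,j}$
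using (\ref{cs}). This gives (\ref{key}).
$\square$\\

Let $A,B$ be $M$-tuples of self-adjoint matrices, possibly of different sizes.
Let $\dist(A,B)$ be the infimum of
$\max_j\nn{U(A_j\oplus0)U^*-B_j\oplus0}$ over finite zero blocks making the
sizes equal and over unitaries $U$. This is a pseudometric, and
\begin{align}\label{sum}
\dist\Big(\bigoplus_tA^t,\bigoplus_tB^t\Big)\le\max_t\dist(A^t,B^t).
\end{align}
We write $A\sim B$ for $\dist(A,B)\le Cw$. Transitivity will be used only a
bounded number of times. A {\em point of type $m$} is a vector $sy_m$ with
$0\le s\le1$, taken together with its label $m\in\Gamma\setminus\{0\}$.

\begin{lem}\label{swindle}
There is a commuting tuple ${\bf D}$ with $X\oplus{\bf D}\sim{\bf D}$.
Each of its joint eigenvalues is a point of some type $m$, and, counting
multiplicity, at most
\begin{align}\label{count}
CW^2|m|^5e^{-I_m-W|m|}N
\end{align}
of them have type $m$.
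\end{lem}
{\it Proof}
Define an isometry $V_0:\ch\to\bigoplus_{m\in\Gamma}\ch$ by
$V_0u=(S_m^{1/2}S^{-1/2}u)_m$. Let $D_j$ be multiplication by $y_{m,j}$ on the
$m$-th summand, and put $A_j=S^{1/2}X_jS^{-1/2}$. Then (\ref{key}) says that
\[
\nn{D_jV_0-V_0A_j}\le Cw.
\]
As $V_0^*D_jV_0$ is self-adjoint, we get $\nn{A_j-A_j^*}\le Cw$.

Put $H=\log S\ge0$. Fix a smooth real function $\chi$ supported in $[-1,1]$
with $\sum_{k\in{\mathbb Z}}\chi(v-k)^2=1$. Let $\ck_{mk}$ be the range of
$S_m^{1/2}S^{-1/2}\chi(H-k)$. Then $\ck=\bigoplus_{m\in\Gamma,\,k\ge0}\ck_{mk}$
is finite dimensional, and $Vu=(V_0\chi(H-k)u)_{k\ge0}$ is an isometry from
$\ch$ into $\ck$. By (\ref{rank}) and $\tau(S)\le40$,
\begin{align}\label{dimk}
\dim\ck_{mk}\le N\min\{e^{-I_m-W|m|},\ 40e^{1-k}\}.
\end{align}
Let $D_j$ act as $y_{m,j}$ on $\ck_{mk}$ as well. The $k$-th component of
$D_jV-VX_j$ is
\[
(D_jV_0-V_0A_j)\chi(H-k)+V_0(A_j-X_j)\chi(H-k)+V_0[X_j,\chi(H-k)].
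\]
Lemma \ref{comm} and (\ref{rad}) therefore give
\begin{align}\label{inter}
\nn{D_jV-VX_j}\le Cw,\qquad\nn{(1+H)^{-1}X_j}\le Cw.
\end{align}

We contract $D$ to zero at a speed depending on $k$. For integers $t\ge0$ let
$\psi_t(v)=(v+1)/(v+1+t)$. Let $\Psi_t$ act as $\psi_t(k)$ on $\ck_{mk}$, and
put $D_j^t=\Psi_tD_j$. For $k,v\ge0$ with $|k-v|\le1$, we have
\[
|\psi_t(k)-\psi_t(v)|\le\frac1{1+v},\qquad
|\psi_{t+1}(k)-\psi_t(k)|\le\frac1{1+v}.
\]
Hence both $\nn{(\Psi_tV-V\psi_t(H))u}$ and $\nn{(\Psi_{t+1}-\Psi_t)Vu}$ are at
most $\nn{(1+H)^{-1}u}$. With (\ref{inter}), we obtain, uniformly in $t$,
\begin{align}\label{hom}
\nn{D_j^tV-V\psi_t(H)X_j}\le Cw,\qquad\nn{(D_j^{t+1}-D_j^t)V}\le Cw.
\end{align}
Let $X_j^t=V^*D_j^tV$, and let $R_j^t$ be the compression of $D_j^t$ to
$(V\ch)^\perp$. The first bound in (\ref{hom}) controls the off-diagonal blocks
of $D_j^t$, so $D^t\sim X^t\oplus R^t$. The second gives $X^t\sim X^{t+1}$.
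Also $X\sim X^0$ by (\ref{inter}), and $X^{T}\sim0$ for a sufficiently large
integer $T$. Using (\ref{sum}) and rearranging the summands, we get
\begin{align*}
X\oplus\bigoplus_{t=1}^TD^t
&\sim X^0\oplus\bigoplus_{t=1}^T(X^t\oplus R^t)
\cong X^T\oplus\bigoplus_{t=1}^T(X^{t-1}\oplus R^t)\\
&\sim\bigoplus_{t=1}^T(X^t\oplus R^t)\sim\bigoplus_{t=1}^TD^t.
\end{align*}
Let ${\bf D}$ be obtained from $\bigoplus_{t=1}^TD^t$ by deleting the blocks
$(m,k,t)$ with $t\ge(k+1)|m|$. These include all blocks with $m=0$.
By (\ref{ym}), the deleted blocks have norm at most $w$, so
$X\oplus{\bf D}\sim{\bf D}$. Put $b=I_m+W|m|\le2W|m|^2$. By (\ref{dimk}), the
number of remaining eigenvalues of type $m$ is at most
\[
|m|\sum_{k\ge0}(k+1)\dim\ck_{mk}\le C|m|(1+b)^2e^{-b}N.
\]
This proves (\ref{count}).
$\square$\\

The factor $e^{-W|m|}$ in (\ref{count}) leaves enough room to find all these
eigenvalues inside $X$ itself.

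\begin{lem}\label{room}
Let $G$ be a commuting tuple whose joint eigenvalues are points of various
types, with at most $e^{-I_m-W|m|/2}N$ of type $m$, counting multiplicity.
There is a self-adjoint tuple $R$ such that $G\oplus R$ has size $N$ and, after
a unitary conjugation, $\nn{X_j-G_j\oplus R_j}\le4w$ for all $j$.
\end{lem}
{\it Proof}
Let $z=sy_m$ be a point of type $m$. Let $\sigma$ be the product state whose
one-site factors are $s\sigma_{m,i}+(1-s)\tau$, so that $\sigma(X_j)=z_j$.
Put $E=\sum_j\cosh(\eta(X_j-z_j))$. By Hoeffding's lemma,
$\sigma(E)\le Me^{W/2}$. Hence the spectral projection $Q_z$ of $E$ for
$[0,e^W]$ satisfies $\sigma(Q_z)\ge\frac34$. The function $\cosh\sqrt v$ is
convex, so every unit vector $u$ in the range of $Q_z$ satisfies
$\cosh(\eta\nn{(X_j-z_j)u})\le e^W$. Therefore
\begin{align}\label{apx}
\nn{(X_j-z_j)u}\le2w,\qquad1\le j\le M.
\end{align}
Let $f=\bigotimes_if_i$ be the density of $\sigma$ with respect to $\tau$.
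By convexity of the relative entropy at each site, $\sigma(\log f)\le I_m$.
As $\nn{\log f_i}\le2\eta|m|$, the variance of $\log f$ in $\sigma$ is at most
$4W|m|^2$. For $b=I_m+4\sqrt W|m|$, Chebyshev's inequality gives
$\sigma(1_{\{f>e^b\}})\le\frac14$. From $f\le e^b+f1_{\{f>e^b\}}$ we get
$\frac34\le e^b\tau(Q_z)+\frac14$, that is,
\[
\tau(Q_z)\ge q_m:=\tfrac12e^{-I_m-4\sqrt W|m|}.
\]

List the joint eigenvalues of $G$, with multiplicity, in increasing order of
$q_m$. For each $z$ in turn, choose a unit vector $u_z$ in the range of $Q_z$
that is orthogonal to $u$, $X_ju$ and $X_j^2u$ for every $j$ and every
previously chosen vector $u$. To see that this is possible, note that at most
$(2M)^l$ labels $m'$ have $|m'|=l$. If $z$ has type $m$, the number of earlier
vectors is therefore at most
\[
N\sum_{m'\ne0:\,q_{m'}\le q_m}e^{-I_{m'}-W|m'|/2}
\le2Nq_m\sum_{l\ge1}\big(2Me^{-W/2+4\sqrt W}\big)^l<\frac{Nq_m}{2M+1}
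\]
for large $K$. Each earlier vector imposes $2M+1$ linear conditions, and $Q_z$
has rank at least $Nq_m$.

The vectors $u_z$ are orthonormal. For each fixed $j$, the vectors
$(X_j-z_j)u_z$ are also mutually orthogonal. By (\ref{apx}), the isometry $U$
with columns $u_z$ satisfies $\nn{X_jU-UG_j}\le2w$. Take for $R_j$ the
compression of $X_j$ to the orthogonal complement of the range of $U$.
$\square$\\\\
{\it Proof of Theorem \ref{main}}\\
Take ${\bf D}$ from Lemma \ref{swindle}, and let $N_0$ be its size.
For each joint eigenvalue $z$ of ${\bf D}$ of type $m$, form the chain of points
\[
\frac l{|m|}\,z,\qquad l=0,1,\dots,|m|-1,
\]
all with type $m$. Let $G$ be the diagonal tuple made of these chains.
By (\ref{count}), it has at most $CW^2|m|^6e^{-I_m-W|m|}N$ points of type $m$.
For large $K$, Lemma \ref{room} applies, and $X$ is within $4w$ of a unitary
conjugate of $G\oplus R$.

Adding ${\bf D}$ to $G$ appends the point $l=|m|$ to each chain. Delete the
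zero at $l=0$ and move every other point down one step. This gives back $G$,
and by (\ref{ym}) each step has length at most $w$ in every coordinate.
Hence $G\oplus{\bf D}\sim G$, and
\[
G\oplus R\sim G\oplus R\oplus{\bf D}\sim X\oplus{\bf D}\sim{\bf D}.
\]

It remains to remove the added zero blocks. Every chain contains a zero, so
$G\oplus R\cong X'\oplus0$, where $X'$ has size $N-N_0$. As $X'\sim{\bf D}$,
there is a Hilbert space of dimension at least $N$ carrying copies of
$X'\oplus0$ and ${\bf D}\oplus0$ that differ by at most $Cw$.
These copies are supported on subspaces of dimensions $N-N_0$ and $N_0$.
Choose a subspace of dimension $N$ containing both supports. It reduces both
tuples. The restriction of the first is unitarily equivalent to $G\oplus R$,
and the restriction of the second is commuting. Transporting the latter to
$\ch$, we obtain commuting $Y_j$ with $\nn{X_j-Y_j}\le Cw$.
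$\square$\\\\
{\it Proof of Corollary \ref{local}}\\
In this proof the constants depend on $\nu,r,d$. Cut the cube into boxes with
sides between $l$ and $2l$, and drop the at most $Cn/l$ terms not supported in
one box. Regard each box as a site. There are at most $n/l^\nu$ boxes, each of
dimension at most $d^{(2l)^\nu}$, and the remaining operators are additive of
size $Cl^\nu$. By Theorem \ref{main},
\[
\frac1n\nn{X_j-Y_j}\le\frac Cl+
C\min\Big\{l^\nu\sqrt{\frac{\log M}n},\ l^{\nu/2}\sqrt{\frac Mn}\Big\}.
\]
Take for $l$ the integer part of $(n/\log M)^{1/(2\nu+2)}$ or of
$(n/M)^{1/(\nu+2)}$. If this integer is zero, the corresponding bound holds
with $Y_j=0$.
$\square$\\\\
{\it Proof of Corollary \ref{test}}\\
For $a\ne b$, let $X_{ab}$ be the sum over $i$ of the support projections of
$(A_{a,i}-A_{b,i})_+$. By (\ref{fci}),
\[
\varphi_a(X_{ab})-\varphi_b(X_{ab})
=\frac12\sum_i\Tr|A_{a,i}-A_{b,i}|\ge\Delta_{ab}.
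\]
Apply Theorem \ref{main} to these $q(q-1)$ operators and take a joint eigenbasis
of the $Y_{ab}$. The variance of $X_{ab}$ in a product state $\varphi$ is at
most $n$, so $\varphi((Y_{ab}-\varphi(X_{ab}))^2)\le Cn\log q\log d$.
Let $T_{ab}$ be the spectral projection of $Y_{ab}$ above the midpoint of
$\varphi_a(X_{ab})$ and $\varphi_b(X_{ab})$, and use Chebyshev's inequality.
$\square$

\section{Proof of Proposition \ref{lower}}
In both parts, let $Y$ be a commuting self-adjoint tuple and
$\delta=\max_j\nn{X_j-Y_j}$.

(i) Here $[X_1,X_2]=2iX_3$. Some joint unit eigenvector $u$ of $Y$ has
$Y_3$-eigenvalue at least $n-\delta$, so $(X_3u,u)\ge n-2\delta$.
The standard deviations of $X_1$ and $X_2$ in $u$ are at most $\delta$.
The uncertainty relation gives $\delta^2\ge n-2\delta$, as claimed.

(ii) For large $n$ there is an integer $t\equiv n\pmod2$ with $0<t\le n$ and
$0.25\le t^2/(n\log M)\le0.26$. Let $c=(c_1,\dots,c_n)$ have independent
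entries, uniform on the six signed coordinate vectors of ${\mathbb R}^3$.
Let $X(c)$ be the sum over $i$ of the signed Pauli matrix in direction $c_i$ at
site $i$. For every $c$, the entropy bound for binomial coefficients shows that
the fraction of eigenvalues of $X(c)$ equal to $t$ is
\begin{align}\label{bin}
2^{-n}\binom n{(n+t)/2}\ge\frac{2^{-t^2/n}}{n+1}\ge M^{-0.29}
\end{align}
for large $n$.

Let $b=(b_1,\dots,b_n)$ with $b_i$ in the unit ball of ${\mathbb R}^3$.
Comparing Taylor coefficients, we have
${\mathbb E}e^{sc_i\cdot b_i}\le\frac23+\frac13\cosh s\le e^{s^2/6}$.
Therefore
\[
{\mathbb P}(c\cdot b\ge0.9t)\le e^{-3(0.9t)^2/(2n)}\le M^{-0.3}.
\]
Take $M$ independent samples $c^{(j)}$ and put $X_j=X(c^{(j)})$. For fixed $b$,
Hoeffding's inequality shows that the fraction of $j$ with
$c^{(j)}\cdot b\ge0.9t$ exceeds $2M^{-0.3}$ with probability at most
$e^{-2M^{0.4}}$. At most $(2n+1)^{3n}$ choices of $b$ have all coordinates in
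$n^{-1}{\mathbb Z}$, so we can fix samples for which this happens for none of
them. Rounding the coordinates of a general $b$ toward zero changes $c\cdot b$
by at most $1$. Thus, for every $b$, the fraction of $j$ with
$c^{(j)}\cdot b\ge0.9t+1$ is at most $2M^{-0.3}$.

Choose a joint eigenbasis of $Y$. By (\ref{bin}) and Weyl's inequality, for each
$j$ at least a fraction $M^{-0.29}$ of its vectors $u$ satisfy
$(X_ju,u)\ge t-2\delta$. Hence some $u$ satisfies this for at least a fraction
$M^{-0.29}>2M^{-0.3}$ of the indices $j$. But $(X_ju,u)=c^{(j)}\cdot b$, where
the $b_i$ are the one-site Bloch vectors of $u$. It follows that
$t-2\delta<0.9t+1$, so $\delta\ge\frac1{50}\sqrt{n\log M}$ for large $n$.
$\square$

\appendix
\section{Appendix}
We keep the parameters of Section 2. An additive operator $\sum_iZ_i$ is
{\em centered} for a product state $\rho$ if $\rho(Z_i)=0$ for every $i$.
Given a compact set $\cf$ of positive operators, a self-adjoint $A$ and $c>0$,
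we write $A\prec c$ if $A\le cF'$ for some $F'$ in the convex hull $\conv\cf$.
The set $\{A:A\prec1\}$ is closed and convex, so such bounds may be added and
integrated.

\begin{lem}\label{family}
There is a compact set $\cf$ of positive product operators that contains $1$,
is invariant under conjugation by product unitaries, and satisfies
$\tau(F)\le1$ for all $F\in\cf$. To each $F\in\cf$ one can assign a product
state $\rho_F$, with $\rho_1=\tau$, so that the following holds.
If $L=L^*$ and $Z$ are additive of sizes $2$ and $6$, and both are centered for
$\rho_F$, then
\begin{enumerate}
\item[(i)] $e^{\lambda L}Fe^{\lambda L}\prec M^C$,
\item[(ii)] $e^{\lambda L}ZFZ^*e^{\lambda L}\prec M^Cw^2$,
\item[(iii)] $ZFZ^*-4w^2F\prec w^2/M$.
\end{enumerate}
\end{lem}
{\it Proof}
First let $\kappa=M$, so that $\lambda=n^{-1/2}$. Take all positive product
operators with $\tau(F)=1$, and let $\rho_F=\tau(F\,\cdot)$.
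For $|\zeta|\le\lambda$, the product operator $G=e^{\lambda L}e^{\zeta Z}$
satisfies $\tau(GFG^*)\le(1+C\lambda^2)^n\le C$, because the linear terms
vanish by centering. Hence $GFG^*\prec C$, and $\zeta=0$ gives (i).
By Cauchy's formula, $Z$ is the average of $\zeta^{-1}e^{\zeta Z}$ over the
circle $|\zeta|=\lambda$. Thus (\ref{cs}) gives
\[
e^{\lambda L}ZFZ^*e^{\lambda L}\prec Cn=\frac{Cw^2}{K^2M}.
\]
This proves (ii), and also (iii) on taking $L=0$.

Now let $\kappa<M$. Put $p=2\lceil\log d\rceil$. Then $p$ is even,
$d^{1/p}\le2$, $p\lambda\le C/K$ and $pn\lambda^2\le C\log M$.
Let $\cf$ consist of the operators
\[
F=\bigotimes_i\frac{1+a_i}{1+d_i^{-1/p}},\qquad a_i\ge0,\quad\Tr a_i^p=1.
\]
We have $\tau(a_i)\le d_i^{-1/p}$, so $\tau(F)\le1$, and scalar $a_i$ give
$F=1$. For each $F$ fix such a representation, using the scalar one for $F=1$.
Let $\rho_F$ be the product state whose $i$-th factor $\rho_i$ has density
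proportional to $a_i^{p-1}(1+a_i)$. The trace of this matrix lies in $[1,3]$.

We claim that, if $G_i\ge0$, $\nn{G_i-1}\le C\lambda$ and
$|\rho_i(G_i)-1|\le C\lambda^2$, then
\begin{align}\label{tilt}
F^{1/2}\Big(\bigotimes_iG_i\Big)F^{1/2}\prec M^C.
\end{align}
Drop the index $i$ and write $(1+a)^{1/2}G(1+a)^{1/2}=1+a+R$.
Then the Schatten norm satisfies $\nn R_p\le C\lambda$, and
$|\Tr a^{p-1}R|\le C\lambda^2$. Expanding the power and using H\"older's
inequality, we get
\[
\Tr(a+R)^p\le1+p\Tr a^{p-1}R+\sum_{k=2}^p\binom pk\nn R_p^k
\le1+Cp^2\lambda^2.
\]
Hence $r=\nn{a+R}_p$ satisfies $0<r\le1+Cp\lambda^2$. With $a'=|a+R|/r$,
\[
0\le1+a+R\le(1+Cp\lambda^2)(1+a').
\]
Taking the tensor product proves (\ref{tilt}), since
$e^{Cpn\lambda^2}\le M^C$.

Put $\tilde L=F^{-1/2}LF^{1/2}$ and $\tilde Z=F^{-1/2}ZF^{1/2}$.
These are additive of bounded size, because $1\le1+a_i\le2$.
They are centered, because the density of $\rho_i$ commutes with $a_i$.
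Write $\tilde Z=P_1+iP_2$ with $P_1,P_2$ self-adjoint. They are again additive
and centered, and $\tilde Z\tilde Z^*\le2P_1^2+2P_2^2$.
As $\lambda w\ge2$, we have
$v^2\le w^2+w^2e^{-\lambda w}(e^{\lambda v}+e^{-\lambda v})$ for all real $v$.
Therefore
\begin{align}\label{zz}
ZFZ^*=F^{1/2}\tilde Z\tilde Z^*F^{1/2}\le4w^2F+
2w^2e^{-\lambda w}\sum_{P=\pm P_1,\pm P_2}F^{1/2}e^{\lambda P}F^{1/2}.
\end{align}
For each of these $P$, and for $P=0$, the one-site factors of
$e^{\lambda\tilde L}e^{\lambda P}e^{\lambda\tilde L^*}$ satisfy the assumptions
of (\ref{tilt}). Thus
\[
e^{\lambda L}F^{1/2}e^{\lambda P}F^{1/2}e^{\lambda L}\prec M^C.
\]
For $P=0$ this is (i), and with (\ref{zz}) it gives (ii). Taking $L=0$ and
using $e^{-\lambda w}\le M^{-K}$ in (\ref{zz}), we obtain (iii).
$\square$

\begin{lem}\label{comm}
Let $S\ge1$ and $X=X^*$ be matrices. Put $H=\log S$ and $A=S^{1/2}XS^{-1/2}$,
and assume $\nn{A-A^*}\le\delta$. Let $\chi$ be the function fixed in the proof
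of Lemma \ref{swindle}. Then, for every vector $u$,
\begin{enumerate}
\item[(i)] $\nn{(A-X)\chi(H-k)u}\le4\delta\nn{\chi(H-k)u}$ for all
$k\in{\mathbb Z}$,
\item[(ii)] $\sum_{k\in{\mathbb Z}}\nn{[\chi(H-k),X]u}^2\le C\delta^2\nn u^2$,
\item[(iii)] if also $\pm X\le\delta(1+H)$, then $\nn{(1+H)^{-1}X}\le2\delta$.
\end{enumerate}
\end{lem}
{\it Proof}
Put $B=A-A^*=S^{-1/2}[S,X]S^{-1/2}$. Comparing matrix elements in an eigenbasis
of $S$, we find
\begin{align*}
A-X&=B-\int_0^\infty e^{-t\sqrt S}B\sqrt Se^{-t\sqrt S}\,dt,\\
[H,X]&=\int_0^\infty\frac{\sqrt S}{S+t}\,B\,\frac{\sqrt S}{S+t}\,dt.
\end{align*}
On the range of $\chi(H-k)$ we have $e^{(k-1)/2}\le\sqrt S\le e^{(k+1)/2}$.
So the first integral has norm at most $e\delta$ on this range, which proves (i).
The second formula applies a unital completely positive map to $B$, so
$\nn{[H,X]}\le\delta$.

For $0\le\phi\le2\pi$ let $f_\phi(v)=\sum_ke^{ik\phi}\chi(v-k)$.
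The function $e^{-i\phi v}f_\phi(v)$ has period $1$, and each of its derivatives
is bounded uniformly in $\phi$. Hence
$f_\phi(v)=\sum_lc_le^{i(\phi+2\pi l)v}$ with $\sum_l|c_l||\phi+2\pi l|\le C$.
Since $\nn{[e^{isH},X]}\le|s|\delta$, we get $\nn{[f_\phi(H),X]}\le C\delta$.
By Parseval's identity, the left side of (ii) is the average of
$\nn{[f_\phi(H),X]u}^2$ over $\phi$. This proves (ii).

Finally let $P=1+H\ge1$. From
$P^{-1/2}=\frac1\pi\int_0^\infty t^{-1/2}(P+t)^{-1}dt$ we get
$\nn{[P^{-1/2},X]}\le\delta/2$. The assumption of (iii) gives
$\nn{P^{-1/2}XP^{-1/2}}\le\delta$. Now use
$P^{-1}X=P^{-1/2}XP^{-1/2}+P^{-1/2}[P^{-1/2},X]$.
$\square$

\end{document}
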